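\documentclass[11pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\allowdisplaybreaks[1]
\numberwithin{equation}{section}

\newtheorem{theorema}{Theorem}
\renewcommand{\thetheorema}{\Alph{theorema}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\mcL}{\mathcal{L}}
\newcommand{\mcI}{\mathcal{I}}
\newcommand{\mcN}{\mathcal{N}}
\newcommand{\mcT}{\mathcal{T}}
\newcommand{\mcW}{\mathcal{W}}
\newcommand{\mcQ}{\mathcal{Q}}
\newcommand{\mcK}{\mathcal{K}}
\newcommand{\mcY}{\mathcal{Y}}
\newcommand{\sfS}{\mathsf{S}}
\newcommand{\sfM}{\mathsf{M}}
\newcommand{\sfd}{\mathsf{d}}
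\newcommand{\ii}{\mathrm{i}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\vac}{U_{\mathrm{vac}}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sep}{sep}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title{Stable Vortex Solitons of Every Knot Type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every knot and every link is the vortex set of a stable soliton of the abelian Higgs equations in $\R^3$ with a uniform background charge, when the charge is small and the coupling lies slightly below its critical value. The solitons are smooth travelling waves of finite energy, and their zero sets have no additional components. They form a set that is orbitally stable in the energy space, with no symmetry imposed on the perturbations. Our Arnold-type argument minimizes a conserved combination of energy and momentum near a braided vortex ring. The strands of the braid neither cross nor separate, because the background charge makes parallel vortices interact like sticky hard discs.
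\end{abstract}

\tableofcontents

\section{Introduction}

This paper concerns a question that goes back to Kelvin \cite{Kelvin}: can a vortex filament of a prescribed knot type travel through a homogeneous medium, keep its shape, and be stable? For the circle, Aiki and Higaki \cite{AH} proved nonlinear stability under the Localized Induction Equation (LIE) $\mathbf{x}_t=\mathbf{x}_s\times\mathbf{x}_{ss}$ by an Arnold-type combination of an energy and the fluid impulse. For knots, the LIE leaves out an essential effect, since it lets strands pass through one another. We therefore work with a field equation that resolves the vortex cores and allows reconnection, the abelian Higgs system with background charge $\rho>0$:
\begin{equation}
\label{AH}
\tag{AH}
\left\{
\begin{aligned}
&u_{tt}-2\ii\rho u_t=\Delta_Au+\tfrac\lambda2(1-|u|^2)u,\\
&A_{tt}+\curl\curl A=\ip{\ii u}{Du},\\
&\ip{\ii u}{u_t}-\dv A_t=\rho(|u|^2-1).
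\end{aligned}
\right.
\end{equation}
Here $u(x,t)\in\C$, $A(x,t)\in\R^3$, $x\in\R^3$, $D=\nabla-\ii A$, $\Delta_A=D\cdot D$, and $\ip{z}{z'}=\Re(\bar zz')$. For the field $e^{-\ii\rho t}u$, these are the Maxwell--Higgs equations in the temporal gauge with a uniform neutralizing charge; see \cite{Lee}. They describe a relativistic charged superfluid. The vortex filaments are the components of $\{u=0\}$, and $\lambda=1$ is the critical coupling. Formally, the balance between the tension $m$ of a slow filament and the Magnus force gives the LIE with coefficient $m/(2\pi\rho)$. A ring of radius $R$ then travels with speed $v=m/(2\pi\rho R)$.

Following Arnold's principle \cite{Arnold}, we look for local minimizers of a conserved functional whose main part is $H-v\Pi$, where $H$ is the energy and $\Pi$ is the axial momentum. Every link can be drawn as a closed braid near a large circle \cite{Alexander}. Let $w_1(\theta),\dots,w_N(\theta)\in\C$ be the displacements of the strands, the real part being radial. Tension and impulse alone give the quadratic form $\int\sum_j(|w_j'|^2-(\Re w_j)^2)\,d\theta$. For $N\ge2$ this form is indefinite, so one strand can expand at the expense of another. A similar long-wave effect destabilizes the arcs of angle greater than $\pi$ in \cite{AH}. A stable knot needs a force that holds the strands together and also prevents them from crossing.

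The main observation is that \eqref{AH} supplies such a force. The background charge couples the density to the electric potential. If $0<1-\lambda<4\rho$, the two coupled modes have complex masses, and the interaction of two vortices oscillates with their distance. For small $\rho$ it has a well of width $O(1)$ at a distance $a\asymp1/\rho$, protected on the inner side by a much higher wall. In units of $a$, the vortices become hard discs that gain energy when they touch. We show that, after normalization and up to a bounded error, $H-v\Pi$ is bounded below by
\begin{equation}
\label{eq.intro}
\int_0^{2\pi}\Big(\frac\pi2\sum_j\big(|w_j'|^2-(\Re w_j)^2\big)+\Lambda^2\Phi(w)\Big)\,d\theta .
\end{equation}
Here $\Phi$ essentially counts the contacts missing from an optimal cluster, and $\Lambda$ is proportional to $R$. Performing a given braid costs at most $C\Lambda$, whereas pulling the strands a distance $d_0$ apart costs about $d_0\Lambda$. This produces an energy barrier around every braid.

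\subsection{Overview of Our Results}

The phase space $X$ consists of the data $Z=(u,A,u_t,A_t)$ with $(u-1,A)\in H^1$ and $(u_t,A_t)\in L^2$ that satisfy the third equation of \eqref{AH}, the Gauss law. The distance $\dist$ is measured in the gauge-covariant $H^1\times L^2$ norm; see Section \ref{sec.setting}. A link is a nonempty finite union of disjoint smooth embedded closed curves.

\paragraph{Existence.}

\begin{theorema}
\label{thm.A}
Let $\Gamma\subset\R^3$ be a link and let $0<\kappa<4$. There exists $\rho_0>0$ such that, for $0<\rho<\rho_0$ and $\lambda=1-\kappa\rho$, there is a nonempty set $\sfS\subset X$ with the following properties.
\begin{enumerate}
\item $\sfS$ is invariant under translations and gauge transformations, and compact modulo these.
\item Up to gauge, every element of $\sfS$ is the initial datum of a smooth travelling wave of \eqref{AH} with velocity $c\be_3$, $0<c<1$.
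\item For every such wave, $0$ is a regular value of $u$, and the whole zero set $\{u=0\}$ is isotopic to $\Gamma$.
\end{enumerate}
\end{theorema}

\paragraph{Stability.}

By a solution of \eqref{AH} we mean a distributional solution that is continuous in time with values in $X$ and conserves $H$ and $\Pi$.

\begin{theorema}
\label{thm.B}
The set $\sfS$ in Theorem \ref{thm.A} is orbitally stable. That is, for every $\varepsilon_1>0$ there exists $\delta_1>0$ such that every solution of \eqref{AH} with $\dist(Z(0),\sfS)<\delta_1$ satisfies
\[
\dist(Z(t),\sfS)<\varepsilon_1
\]
on its whole interval of existence.
\end{theorema}

The perturbations in Theorem \ref{thm.B} need not have any symmetry or preserve the momentum, and $\delta_1$ is independent of the length of the time interval. The stability is not due to a topological charge: the fields $(u,A)$ form an affine space containing the vacuum.

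We note the limits of these statements. The threshold $\rho_0$ depends on $\Gamma$. Thus any finite list of links is realized by a single equation, but we do not prove that a single equation realizes all links. As in \cite{CL}, stability is proved for a set of minimizers, and uniqueness is not asserted. We do not discuss the Cauchy problem; for $\rho=0$, see \cite{EM}.

\subsection{Contribution and Related Results}

\paragraph{Knotted vortex filaments.}

The LIE has rigidly moving torus knots \cite{Kida}, whose linear stability is studied in \cite{CI}. Steady Euler flows with vortex tubes of arbitrary link type were constructed in \cite{EPS1}. These flows have infinite energy, and no dynamical stability is proved for them. Arbitrary links also occur among the vortex lines of small solutions of the Ginzburg--Landau equations in a cylinder \cite{EPS2}. For the Gross--Pitaevskii equation, any smooth closed embedded solution of the LIE is followed by a vortex line on a compact time interval \cite{dPJMW}, while simulations show a large variety of knots untying \cite{KKI}. Theorems \ref{thm.A} and \ref{thm.B} combine an arbitrary link type, finite energy, and nonlinear stability uniformly in time. They concern a charged fluid, and we make no claim about the Euler or Gross--Pitaevskii equations.

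\paragraph{Knotted solitons.}

Faddeev and Niemi \cite{FN} revived Kelvin's question in field theory. Stable knots have been found numerically in the Faddeev model \cite{BS} and in two-component superconductors \cite{RGB}; see \cite{RV} for a survey. Lin and Yang \cite{LY} proved that the Faddeev energy has minimizers for infinitely many Hopf charges, without determining their knot types. We are not aware of a published proof, for any local translation-invariant field equation in $\R^3$, that an arbitrary link can be carried by a stable soliton.

\paragraph{Interaction of planar vortices.}

Our main external input is the linear stability of the degree-one vortex, due to Gustafson and Sigal \cite{GS1}. The superposition ansatz and the orthogonal decomposition in Section \ref{sec.planar} are adapted from \cite{GS2}. The formula for the interaction is a version of the point-source picture of Speight \cite{Speight}. In the physics literature, non-monotone vortex interactions were computed for a nonrelativistic charged fluid in \cite{ST}, and oscillatory screening in a charged condensate appears in \cite{DLP}. Here we locate a regime in which the interaction provably reduces to the sticky-disc potential of \cite{HR}, and we use it to bind braids.

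\paragraph{Variational methods.}

Producing local minimizers from a limiting energy goes back to Kohn and Sternberg \cite{KS}. Montero, Sternberg and Ziemer \cite{MSZ} obtained stable vortex lines in this way, held in place by the shape of the domain. A reduced energy for nearly parallel filaments with logarithmic interaction was derived in \cite{CJ}. In our setting there is no boundary or pinning potential, and it is the conserved momentum that keeps the ring from shrinking.

\bigskip

Section \ref{sec.setting} introduces the conserved quantities. Section \ref{sec.planar} studies planar vortices, and Section \ref{sec.ring} constructs the energy barrier. Theorems \ref{thm.A} and \ref{thm.B} are proved in Section \ref{sec.solitons}.

\subsection*{Notation}

\begin{itemize}
\item We fix $\kappa\in(0,4)$ and put $\lambda=1-\kappa\rho$. The constants $C,c_0>0$ may change from line to line and depend only on $\kappa$ and the number $N\ge2$ of strands. The symbols $O(\cdot)$, $o(\cdot)$ and $\asymp$ refer to $\rho\to0$ with all other parameters fixed. They are uniform in the fields considered, and $\rho$ is always taken small enough.

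\item $(\cdot,\cdot)$ and $\|\cdot\|$ are the real $L^2$ product and norm on the domain at hand. We write $B(x,r)$ for a ball and $B_r=B(0,r)$.

\item For $U=(u,A)$ in two or three dimensions, we set $F_{kl}=\partial_kA_l-\partial_lA_k$, $J=\ip{\ii u}{Du}$, and
\[
U^\chi=(e^{\ii\chi}u,A+\nabla\chi),\qquad L_U\chi=(\ii\chi u,\nabla\chi),\qquad T_kU=(D_ku,(F_{kl})_l).
\]
The vacuum is $\vac=(1,0)$.

\item For a configuration $w=(w_1,\dots,w_N)$ of points in $\C=\R^2$, $\sep w$ and $\diam w$ are the least and the greatest mutual distance. Configurations are identified up to relabelling. A closed braid is a continuous loop of configurations of distinct points.
\end{itemize}

\section{Variational Setting}
\label{sec.setting}

\subsubsection*{Function Spaces}

Write $P=(p,E)$ for $(u_t,A_t)$, so that $L_U^*P=\ip{\ii u}{p}-\dv E$. Define
\[
X:=\big\{Z=(U,P): U-\vac\in H^1(\R^3),\ P\in L^2(\R^3),\ L_U^*P=\rho(|u|^2-1)\big\}.
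\]
A gauge transformation $\chi\in H^2(\R^3)$ maps $Z$ to $(U^\chi,e^{\ii\chi}p,E)$. For $\zeta=(\xi,\alpha)$, put
\[
\|\zeta\|_{H^1_A}^2:=\|(\nabla-\ii A)\xi\|^2+\|\nabla\alpha\|^2+\|\zeta\|^2,
\]
and
\[
\dist(Z,\sfS):=\inf_{Z_*\in\sfS}\big(\|U-U_*\|_{H^1_{A_*}}+\|P-P_*\|\big).
\]

\subsubsection*{Conserved Quantities}

The Ginzburg--Landau energy is
\[
G(U;\Omega):=\int_\Omega g(U),\qquad g(U):=\tfrac12|Du|^2+\tfrac12|\curl A|^2+\tfrac\lambda8(1-|u|^2)^2,
\]
and we omit $\Omega$ when it is the whole space. Set
\[
q(U):=\ip{\ii(u-1)}{\nabla u}+(1-|u|^2)A,\qquad \mu(U):=\curl q=\curl(J+A).
\]
The vorticity $\mu$ is gauge invariant. The impulse, energy and momentum are
\[
\mcI[U]:=\int_{\R^3}q_3,\qquad H[Z]:=\tfrac12\|P\|^2+G(U),\qquad \Pi[Z]:=-(P,T_3U)+\rho\,\mcI[U].
\]
They are continuous polynomials in $(U-\vac,P)\in H^1\times L^2$. By the Gauss law, $\Pi$ coincides on $X$ with the Noether momentum $-(P,\partial_3U)+\rho\int\ip{\ii(u-1)}{\partial_3u}$.

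To account for the electrostatic energy, we introduce the density
\[
e(U,\phi):=g(U)+\rho\phi(|u|^2-1)-\tfrac12|\nabla\phi|^2-\tfrac12|u|^2\phi^2 .
\]
For $Z\in X$ and any real $\phi\in H^1(\R^3)$, the Gauss law gives
\begin{equation}
\label{eq.dual}
H[Z]=\tfrac12\|P-L_U\phi\|^2+\int_{\R^3}e(U,\phi).
\end{equation}

The next lemma controls the field away from the vortices. Let $Y(x):=\frac12\be_3\times x$.

\begin{lemma}
\label{lem.gauge}
There exists $\delta_0>0$ with the following property. Let $U\in\vac+H^1$, let $\Omega\subset\R^3$ be open, and suppose that $G_\Omega:=G(U;\Omega+B_3)\le\delta_0$.
\begin{enumerate}
\item[(i)] There is $\chi\in H^2_{\rm loc}(\Omega;\R/2\pi\Z)$ with
$\|U^\chi-\vac\|_{H^1(\Omega)}^2+\|q(U^\chi)\|_{L^1(\Omega)}\le CG_\Omega$.
\item[(ii)] If $\eta\in C_c^\infty(\R^3;[0,1])$ and $\operatorname{supp}(1-\eta)\subset\Omega$, then
\[
\Big|\mcI[U]-\int\eta Y\cdot\mu\Big|\le C\big(1+\sup|x||\nabla\eta|\big)G_\Omega .
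\]
In particular, $|\mcI[U]|\le CG(U)$ whenever $G(U)\le\delta_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Take a periodic partition of unity $\{\eta_k\}$ subordinate to unit balls, and keep the balls that meet $\Omega$. Let $G_k$ be the energy in the $k$-th doubled ball. In the Coulomb gauge $\chi_k$ on that ball, $\|A\|_{H^1}^2\le CG_k$, and hence $\|\nabla u\|\le\|Du\|+\|A\|_{L^4}\|u\|_{L^4}\le CG_k^{1/2}$. By the Poincar\'e inequality and the potential term, we can add a constant to $\chi_k$ so that $\|U^{\chi_k}-\vac\|^2_{H^1}\le CG_k$.

If two unit balls meet, then $\chi_l-\chi_k-2\pi n_{lk}$ has $H^2$-norm at most $C(G_k+G_l)^{1/2}$ on the intersection of their doubles, for some $n_{lk}\in\Z$. These functions are uniformly small, so the integers $n_{lk}$ form a cocycle. Therefore the formula $\chi:=\chi_k+\sum_l\eta_l(\chi_l-\chi_k-2\pi n_{lk})$ on the $k$-th ball defines $\chi$ modulo $2\pi$. Since $q$ vanishes to second order at $\vac$, summing the local estimates proves (i).

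(ii) Let $\eta^L=\eta^1(\cdot/L)$ be a standard cutoff. Since $\curl Y=\be_3$ and $q\in L^1$, we have $\mcI[U]=\lim_{L\to\infty}\int\eta^LY\cdot\mu$. On $\Omega$ we have $\mu=\curl q(U^\chi)$. Thus the quantity to be estimated equals $\int\curl((1-\eta)Y)\cdot q(U^\chi)$, and (i) applies.
\end{proof}

The limit formula in the proof also shows that $\mcI$, and hence $\Pi$, is gauge invariant.

\section{Planar Vortices}
\label{sec.planar}

In this section all fields depend on $y\in\R^2$, and $\mu$ denotes the scalar vorticity. For $V=(u,A)$ and $\zeta=(\xi,\alpha)$, define
\begin{multline*}
\mcQ_V(\zeta):=\int\Big(|D\xi|^2+(\curl\alpha)^2+(\dv\alpha)^2+|u|^2|\alpha|^2\\
+\tfrac12(3|u|^2-1)|\xi|^2-4\alpha\cdot\ip{Du}{\ii\xi}\Big).
\end{multline*}
On $\R^2$, this is the Hessian of $G$ at $\lambda=1$ plus the gauge-fixing term $\|L_V^*\zeta\|^2$. We recall the following facts from \cite{JT} and \cite[Theorems 1 and 2, Sections 3--6]{GS1}.

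\begin{theorem}
\label{thm.GS}
For $\lambda=1$, the energy $G$ has a smooth critical point $V_0=(f_0(r)e^{\ii\vartheta},k_0(r)\nabla\vartheta)$, in polar coordinates $(r,\vartheta)$. The profiles increase from $0$ to $1$ and converge exponentially, and
\[
f_0'(0)>0,\qquad F_{12}=\tfrac12(1-f_0^2),\qquad G(V_0)=\pi .
\]
The modes $T_1V_0$ and $T_2V_0$ lie in the kernel of $\mcQ_{V_0}$, and $\mcQ_{V_0}(\zeta)\ge c_0\|\zeta\|^2$ on their orthogonal complement.
\end{theorem}

By radial symmetry and the formula for $F_{12}$,
\begin{equation}
\label{eq.mass}
(T_kV_0,T_lV_0)=\delta_{kl}\int\big(\tfrac12|Du|^2+F_{12}^2\big)=\pi\delta_{kl}.
\end{equation}

\subsection{The Charged Vortex}

The Euler--Lagrange equations of $\int e(U,\phi)$ are
\begin{equation}
\label{eq.planar}
\begin{gathered}
\Delta_Au+\tfrac\lambda2(1-|u|^2)u=(2\rho\phi-\phi^2)u,\qquad \curl\curl A=J,\\
(-\Delta+|u|^2)\phi=\rho(|u|^2-1).
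\end{gathered}
\end{equation}
For a solution, put $n:=1-|u|^2$, $b:=F_{12}$ and $\psi:=(n/2,\phi)$. Computing $\Delta|u|^2$ and $\curl J$, we obtain
\begin{equation}
\label{eq.source}
(-\Delta+1)b=\mu,\qquad(-\Delta+\sfM)\psi=S,\qquad
\sfM:=\begin{pmatrix}\lambda&-2\rho\\2\rho&1\end{pmatrix},
\end{equation}
where
\[
\mu=2\ip{\ii D_1u}{D_2u}+nb,\qquad S=\big(|Du|^2+\tfrac\lambda2n^2-2\rho n\phi-|u|^2\phi^2,\ n\phi\big).
\]
The matrix $\sfM$ is symmetric for the form $[x,x']:=x_1x_1'-x_2x_2'$.

\begin{lemma}
\label{lem.vortex}
The system \eqref{eq.planar} has a solution $(V_\rho,\phi_\rho)$, with $V_\rho$ of the same form as $V_0$ and $\phi_\rho$ radial, such that $(V_\rho-V_0,\phi_\rho)=O(\rho)$ in every $H^k$. The functions $\psi$, $b$, $Du$, and each of their (covariant) derivatives, are $O(e^{-0.99|y|})$.
\end{lemma}

\begin{proof}
The equations preserve the stated form. Perturbations $\zeta$ of that form satisfy $L_{V_0}^*\zeta=0$ and are orthogonal to $T_kV_0$. At $\rho=0$, the linearization is thus the direct sum of the operator of $\mcQ_{V_0}$ and $-\Delta+f_0^2$. Both are isomorphisms from $H^2$ to $L^2$ in this class. The implicit function theorem and elliptic regularity give the first assertion.

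We have $\bar uDu=-\frac12\nabla n+\ii J$ and $|J|=|\nabla b|$. Hence, where $|u|\ge1/2$, the function $\Psi:=(\psi,b)$ satisfies
\[
|(-\Delta+1)\Psi|\le C\big(\rho+|\Psi|+|\nabla\Psi|\big)\big(|\Psi|+|\nabla\Psi|\big).
\]
For small $\rho$, the first bracket is as small as we wish outside a fixed disc. Testing with $e^{1.99\min(|y|,L)}\Psi$ and letting $L\to\infty$, we bound $e^{0.995|y|}\Psi$ in $H^1$. Interior estimates for \eqref{eq.source} give the pointwise bounds.
\end{proof}

The tension of the charged vortex is $m:=\int e(V_\rho,\phi_\rho)=\pi+o(1)$. Its vorticity is radial, and $\int\mu=2\pi$ by Stokes' theorem.

\subsection{Sticky Discs}

Let $I_0,K_0$ be the modified Bessel functions, and let $\mu,S$ be the sources of the charged vortex. Define
\[
\beta:=\frac1{2\pi}\int I_0(|y|)\mu\,dy\in\R,\qquad\gamma:=\frac1{2\pi}\int I_0(\sqrt\sfM|y|)S\,dy\in\R^2,
\]
and
\[
W(r):=2\pi\big(\beta^2K_0(r)-[\gamma,K_0(\sqrt\sfM r)\gamma]\big).
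\]
Lemma \ref{lem.super} below identifies $W$ as the pair interaction. We first determine its shape.

\begin{proposition}
\label{prop.W}
There exist $a\asymp1/\rho$ and $\varepsilon>0$ with $\varepsilon^2\asymp a^{-3/2}e^{-a}$ such that
\[
W(a)=-\varepsilon^2,\qquad W\ge-\varepsilon^2\ \text{on }[0.8a,\infty),\qquad|W|\le C\varepsilon^2\ \text{on }[a,\infty).
\]
Moreover, for every $0<\sigma<0.2$, the function $\varepsilon^{-2}W$ tends uniformly to $+\infty$ on $[0.8a,(1-\sigma)a]$ and to $0$ on $[(1+\sigma)a,\infty)$.
\end{proposition}

\begin{proof}
At $\rho=0$ we have $\psi=(b,0)$, so $S=(\mu,0)$. Also $\mu=2f_0f_0'(1-k_0)/r+nb>0$. By dominated convergence, $\beta\to\beta_0$ and $\gamma\to(\beta_0,0)$ for some $\beta_0>0$.

Write $\kappa=4\sin\theta_0$ with $0<\theta_0<\pi/2$. Then $\sfM=\mathrm{Id}-2\rho\mathsf K$, where
$\mathsf K=\big(\begin{smallmatrix}\kappa/2&1\\-1&0\end{smallmatrix}\big)$
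has the eigenvalues $\sin\theta_0\pm\ii\cos\theta_0$. Since $K_0(z)\sim\sqrt{\pi/2z}\,e^{-z}$, the matrix $K_0(\sqrt\sfM t/\rho)/K_0(t/\rho)$ tends to $e^{t\mathsf K}$ locally uniformly in $\Re t>0$. Consequently,
\begin{equation}
\label{eq.limitW}
\frac{W(t/\rho)}{2\pi\beta_0^2K_0(t/\rho)}\to1-\Theta(t),\qquad
\Theta(t):=(e^{t\mathsf K})_{11}=e^{t\sin\theta_0}\,\frac{\cos(t\cos\theta_0-\theta_0)}{\cos\theta_0},
\end{equation}
in $C^1_{\rm loc}(0,\infty)$.

We have $\Theta\le0$ for $t\cos\theta_0\in[\frac\pi2+\theta_0,\frac{3\pi}2+\theta_0]$. The derivative $\Theta'$ has the sign of $-\sin(t\cos\theta_0-2\theta_0)$. Hence, for $t\cos\theta_0\in[\frac{3\pi}2+\theta_0,2\pi]$, we have $\Theta'>0$, and $\Theta$ increases from $0$ to a value greater than $1$. There is therefore $t_*$ in this last range with $\Theta(t_*)=1$, $\Theta'(t_*)>0$, and $\Theta<1$ on $[t_*/2,t_*)$.

By \eqref{eq.limitW}, $W$ has a zero $r_0=(t_*+o(1))/\rho$, and
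\begin{align*}
W(r)&\ge c_0\rho(r_0-r)K_0(r)&&\text{for }t_*/(2\rho)\le r\le r_0,\\
|W(r)|&\le C\rho(r-r_0)K_0(r)&&\text{for }r_0\le r\le2r_0,\\
W(r_0+1)&\le-c_0\rho K_0(r_0).
\end{align*}
For $r\ge2r_0$ we have $|W(r)|\le Ce^{-0.99r}$. Thus the minimum $-\varepsilon^2$ of $W$ on $[t_*/(2\rho),\infty)$ satisfies $\varepsilon^2\asymp\rho K_0(r_0)$ and is attained at some $a=r_0+O(1)$. All the assertions follow from these bounds.
\end{proof}

A \emph{contact} of a configuration with $\sep w\ge1$ is a pair at distance exactly $1$. Let $\nu$ be the largest possible number of contacts among $N$ points, and call a configuration \emph{optimal} if it has $\nu$ contacts. The contact graph of an optimal configuration is connected, since otherwise one component could be translated until it makes a new contact. Hence its diameter is at most $N-1$. Define
\[
\Phi(w):=\nu+\varepsilon^{-2}\sum_{j<k}W(a|w_j-w_k|).
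\]

\begin{lemma}
\label{lem.Phi}
On any fixed bounded set of configurations with $\sep w\ge0.8$, the following hold uniformly: $\Phi\ge-o(1)$; $\Phi\ge1/2$ if $\diam w\ge N$; and $\Phi\to\infty$ if $\sep w\le0.95$.
\end{lemma}

\begin{proof}
Let $\rho\to0$ and $w\to w^*$ along a sequence. By Proposition \ref{prop.W}, $\Phi(w)\to\infty$ if $\sep w^*<1$. Otherwise $\liminf\Phi(w)$ is at least $\nu$ minus the number of contacts of $w^*$. The lemma follows by compactness.
\end{proof}

\subsection{Fields Near a Cluster}

From now on $\Lambda\ge1$ is a parameter independent of $\rho$, and
\begin{equation}
\label{eq.scales}
R:=\frac{\Lambda a}\varepsilon,\qquad v:=\frac m{2\pi\rho R}\le\frac{Ca}R,\qquad\ell:=a^2,\qquad\D:=\{|y|<\ell\}.
\end{equation}
Let $\mcW$ be the set of configurations with $\sep w\ge0.89a$ and $\max|w_j|\le\ell/8$. Since $R\asymp a^{7/4}e^{a/2}$, every $w\in\mcW$ satisfies
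\begin{equation}
\label{eq.small}
\ell e^{-\frac34\sep w}\le R^{-1},\qquad e^{-\frac43\sep w}\le R^{-2}.
\end{equation}
In $|y|\ge\ell/4$, the tails of vortices located at $w\in\mcW$ are smaller than any power of $R^{-1}$. We absorb them in the error terms without comment.

Let $(u_j,A_j,\phi_j)$ be the charged vortex translated to $w_j$, and label its other quantities in the same way. Set $\omega_j:=e^{-0.99|y-w_j|}$ and
\[
V_w=(u_w,A_w):=\Big(\prod_ju_j,\sum_jA_j\Big),\qquad\phi_w:=\sum_j\phi_j .
\]

\begin{lemma}
\label{lem.super}
Let $w\in\mcW$. The residuals of $(V_w,\phi_w)$ in \eqref{eq.planar}, and the differences $J(V_w)-\sum J_j$ and $e(V_w,\phi_w)-\sum e_j$, have norm at most $C/(\ell R)$ in $L^1\cap L^2$. Moreover,
\begin{equation}
\label{eq.pair}
\Big|\int_{\R^2}e(V_w,\phi_w)-Nm-\sum_{j<k}W(|w_j-w_k|)\Big|\le CR^{-2}.
\end{equation}
\end{lemma}

\begin{proof}
By the Leibniz rule and $|u_w|^2=\prod(1-n_j)$, each of the listed functions is bounded by $C\sum_{j\ne k}\omega_j\omega_k$. The first assertion follows from \eqref{eq.small}.

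To prove \eqref{eq.pair}, we expand $e(V_w,\phi_w)-\sum e_j$, using $\bar u_jDu_j=-\frac12\nabla n_j+\ii J_j$ and $J_j\cdot J_k=\nabla b_j\cdot\nabla b_k$. Terms bounded by $\omega_j^2\omega_k^2$ or $\omega_j\omega_k\omega_l$, with distinct indices, contribute at most $Ce^{-\frac43\sep w}$. The terms bilinear in the vortices $j$ and $k$ are
\[
\nabla b_j\cdot\nabla b_k+b_jb_k+[\nabla\psi_j,\nabla\psi_k]+[\psi_j,\sfM\psi_k].
\]
The terms linear in $k$ and nonlinear in $j$ are
\[
-\tfrac12n_k|Du_j|^2-\tfrac\lambda4n_j^2n_k+\rho\phi_jn_jn_k+\tfrac12n_k|u_j|^2\phi_j^2+n_j\phi_j\phi_k=-[\psi_k,S_j],
\]
and similarly with $j$ and $k$ exchanged. By \eqref{eq.source}, the pair therefore contributes
\[
\int\big(b_j\mu_k-[\psi_j,S_k]\big).
\]

Insert $b=\frac1{2\pi}K_0(|\cdot|)*\mu$ and $\psi=\frac1{2\pi}K_0(\sqrt\sfM|\cdot|)*S$, and put $r:=|w_j-w_k|$. The sources are $O(e^{-1.98|y|})$. The kernels are $O(e^{-0.99|y|})$, apart from a logarithmic singularity. Restricting both sources to discs of radius $r/2$ thus changes the integral by at most $Ce^{-4r/3}$. For radial sources on disjoint discs, the mean value property of $-\Delta+1$ and $-\Delta+\sfM$ gives exactly $W(r)$, with the integrals defining $\beta,\gamma$ restricted to $|y|<r/2$. Removing this restriction costs at most $Ce^{-4r/3}$ again.
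\end{proof}

We compare fields on $\D$ by the gauge-invariant pseudometric
\[
\sfd(U,U'):=\min_{\chi\in H^1(\D)}\|U^\chi-U'\|_{L^2(\D)} .
\]
The minimum exists by the direct method. Since $|u_w|\ge1/2$ outside $N$ well separated discs of fixed radius,
\begin{equation}
\label{eq.LL}
\|L_{V_w}\chi\|\ge c_0\|\chi\|_{H^1(\D)}.
\end{equation}
The translation modes of the cluster are
\[
T^j_k:=\Big(D_ku_j\prod_{l\ne j}u_l,\ (F_{ki}(A_j))_i\Big)=-\partial_{w_{j,k}}V_w-L_{V_w}A_{j,k}.
\]
By \eqref{eq.mass}, and because $L_{V_w}^*T_k^j=J_{j,k}(\prod_{l\ne j}|u_l|^2-1)$,
\begin{equation}
\label{eq.modes}
(T^j_k,T^{j'}_{k'})=\pi\delta_{jj'}\delta_{kk'}+o(1),\qquad|(T_k^j,L_{V_w}\chi)|\le o(1)\|\chi\|_{H^1(\D)}.
\end{equation}

We call $U\in L^2(\D)$ \emph{admissible} if $\sfd(U,V_{w^0})<\delta$ for some $w^0$ with $\sep w^0\ge0.9a$ and $\max|w^0_j|\le\ell/9$. The number $\delta\in(0,\delta_0]$ depends only on $N$ and $\kappa$. It is fixed small enough for the next two lemmas.

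\begin{lemma}
\label{lem.centre}
For admissible $U$, the function $\sfd(U,V_w)$ has a unique minimizer $w\in\mcW$, called the \emph{centre} of $U$, and $|w-w^0|\le1$. In a suitable gauge, $U=V_w+\zeta$ with $\|\zeta\|=\sfd(U,V_w)$ and
\begin{equation}
\label{eq.orth}
(\zeta,L_{V_w}\chi)=0\quad\text{for all }\chi\in H^1(\D),\qquad(\zeta,T^j_k)=0 .
\end{equation}
If $U'$ is admissible with centre $w'$, and $d:=\sfd(U,U')\le\delta$, then
\begin{equation}
\label{eq.lip}
\sqrt\pi\,|w-w'|\le\big(1+C(\|\zeta\|+d)+o(1)\big)d .
\end{equation}
\end{lemma}

\begin{proof}
The functions $|u_w|$ are uniformly Lipschitz and are small only near the points $w_j$. Hence $|w-w'|$ is small, after relabelling, whenever $\sfd(V_w,V_{w'})$ is small. Any minimizer on the compact set $\mcW$ is therefore within distance $1$ of $w^0$, and is an interior point. The conditions \eqref{eq.orth} express stationarity with respect to the gauge and to $w$.

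We prove \eqref{eq.lip} for arbitrary minimizers. This also gives uniqueness. Put $V:=V_w$, $t:=|w'-w|$ and $\tau:=\sum_{j,k}(w'_{j,k}-w_{j,k})T^j_k$. Note that $t$ is small with $\delta$. Move $w$ to $w'$ along a segment in unit time, and at the same time change the gauge at the rate $\sum_j(w_j'-w_j)\cdot A_j$. This yields a gauge copy $V'$ of $V_{w'}$, with corresponding mode $\tau'$, such that
\[
\|V'-V+\tau\|_{L^2\cap L^\infty}+\|\tau'-\tau\|\le Ct^2 .
\]
Write $U=V+\zeta$ with $\zeta=(\xi,\alpha)$, and $U'=V'+\zeta'$. Choose $\chi$ with $\|U^\chi-U'\|=d$.

We have $\|V^\chi-V\|\le C(\delta+t)$. By \eqref{eq.LL} applied to $|e^{\ii\chi}-1|$, the same bound holds for $\|e^{\ii\chi}-1\|+\|\nabla\chi\|$. The Poincar\'e inequality on overlapping sets of unit size then gives $\|\chi\|_{H^1}\le C(\delta+t)$, after subtraction of a multiple of $2\pi$. Now
\[
U^\chi-U'=L_V\chi+(V-V')+\zeta-\zeta'+(\varrho,0),\qquad|\varrho|\le\chi^2+|\chi||\xi| .
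\]
Pair this identity with $L_V\chi$. We have $(\zeta,L_V\chi)=0$ and $|(\zeta',L_V\chi)|=|(\zeta',(L_V-L_{V'})\chi)|\le Ct\|\chi\|$. The term containing $\varrho$ is at most $C(\delta+t)\|\chi\|^2_{H^1}$. Thus \eqref{eq.LL} gives $\|\chi\|_{H^1}\le C(d+t)$.

Next pair the identity with $\tau$, using $\|\tau\|_{L^\infty}\le Ct$, $(\zeta,\tau)=0$, $|(\zeta',\tau)|\le Ct^2\|\zeta'\|$ and \eqref{eq.modes}. We obtain
\[
\sqrt\pi\,t\le d+C\big(\|\zeta\|+\|\zeta'\|+d+t+o(1)\big)(d+t).
\]
Since $\|\zeta'\|\le\|\zeta\|+d$, this gives first $t\le Cd$ and then \eqref{eq.lip}.
\end{proof}

The last lemma of this section includes the weights produced by the curvature of the ring. Put $h(y):=1+y_1/R$ and $h_j:=h(w_j)$. Fix $\eta\in C_c^\infty(\D;[0,1])$ with $\eta=1$ for $|y|\le\ell/2$ and $|\nabla^k\eta|\le C\ell^{-k}$ for $k=1,2$.

\begin{lemma}
\label{lem.slice}
Let $U=V_w+\zeta\in H^1(\D)$ be admissible and decomposed as in Lemma \ref{lem.centre}. Put $z:=\|\zeta\|_{H^1_{A_w}}$ and $\phi:=\eta\phi_w$. Then
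\begin{gather}
\int_\D h\,e(U,\phi)\ge m\sum_jh_j+\sum_{j<k}W(|w_j-w_k|)+c_0z^2-CR^{-2},\label{eq.s1}\\
\Big|\int_\D\eta h^2\mu(U)-2\pi\sum_jh_j^2\Big|\le C\Big(\frac1{R^2}+\frac zR+\frac{z^2}\ell\Big),\label{eq.s2}\\
|(L_U\phi,hT_2U)|\le C\rho\,(R^{-1}+z+z^2),\label{eq.s3}\\
|G(U;\Omega)^{1/2}-G(V_w;\Omega)^{1/2}|\le Cz\qquad\text{for }\Omega\subset\D.\label{eq.s4}
\end{gather}
If $\zeta=0$, then \eqref{eq.s1} is an equality up to $O(R^{-2})$.
\end{lemma}

\begin{proof}
The optimal gauge solves a Neumann problem with data in $L^2\times H^{1/2}$, so it preserves $H^1$ regularity. Write $V=V_w=(u,A)$ and $\zeta=(\xi,\alpha)$. The first condition in \eqref{eq.orth} means that $\dv\alpha=\ip{\ii u}\xi$ and that $\alpha$ is tangent to $\partial\D$. After an integration by parts, the part of $\int e(V+\zeta,\phi)$ quadratic in $\zeta$ is therefore $\frac12\mcQ_V(\zeta)+O(\rho)\|\zeta\|^2$.

We show that $\mcQ_V(\zeta)\ge c_0z^2$. Take a partition $\sum_{j=0}^N\eta_j^2=1$ with $|\nabla\eta_j|\le C/a$. For $j\ge1$, let $\eta_j$ equal $1$ on $B(w_j,a/6)$ and vanish outside $B(w_j,a/3)$. Since $(\curl\alpha)^2+(\dv\alpha)^2=|(\partial_1-\ii\partial_2)(\alpha_1+\ii\alpha_2)|^2$, the IMS localization formula gives
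\[
\mcQ_V(\zeta)=\sum_j\mcQ_V(\eta_j\zeta)+o(1)\|\zeta\|^2 .
\]
The term $j=0$ is at least $(1-o(1))\|\eta_0\zeta\|^2$. On $B(w_j,a/3)$, the field $V$ is gauge equivalent to $V_0(\cdot-w_j)+o(1)$ in $C^1$. By \eqref{eq.orth}, the projection of $\eta_j\zeta$ onto the translation modes is $o(1)\|\zeta\|$. Theorem \ref{thm.GS} thus yields $\mcQ_V(\zeta)\ge c_0\|\zeta\|^2$. Since $\D$ is convex, $\|\nabla\alpha\|^2\le\|\curl\alpha\|^2+\|\dv\alpha\|^2$, so we also have $\mcQ_V(\zeta)\ge z^2-C\|\zeta\|^2$. The two bounds prove the claim.

The diamagnetic and Ladyzhenskaya inequalities give $\|\zeta\|_{L^4}^2\le C\|\zeta\|z\le C\delta z$. This implies \eqref{eq.s4}. It also bounds the cubic and quartic terms of $e(V+\zeta,\phi)$ in $L^1$ by $C\delta z^2$. As $h=1+o(1)$, the nonlinear terms contribute at least $c_0z^2$ to \eqref{eq.s1}. After an integration by parts, the linear term consists of the residuals in Lemma \ref{lem.super} and a term containing $\nabla h$. It is at most $Cz/R$ and can be absorbed. The term of order zero is given by \eqref{eq.pair}, because $\int he_j=mh_j$ by radial symmetry and $|h-1|\le\ell/R$. This proves \eqref{eq.s1} and the last assertion.

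For \eqref{eq.s2}, radial symmetry gives $\int\eta h^2\mu_j=2\pi h_j^2+O(R^{-2})$. The difference $\mu(U)-\sum\mu_j$ is the curl of
\[
\Big(J(V)-\sum_jJ_j\Big)+\Big(2\ip{\ii\xi}{Du}+(1-|u|^2)\alpha\Big)+\Big(\ip{\ii\xi}{D\xi}-(2\ip u\xi+|\xi|^2)\alpha\Big).
\]
Move the curl onto $\eta h^2$, whose gradient is at most $C/R$ for $|y|\le\ell/2$ and at most $C/\ell$ everywhere. The second bracket is bounded by $C|\zeta|\sum\omega_j$, and the third has $L^1$-norm at most $Cz^2$. This gives \eqref{eq.s2}.

Finally, $(L_U\phi,hT_2U)=\int h(\phi J_2+F_{21}\partial_1\phi)$, and $\phi=O(\rho)$ in $H^1\cap L^\infty$. For $\zeta=0$, an integration by parts and Lemma \ref{lem.super} bound this by $C\rho/R$. The terms containing $\zeta$ are at most $C\rho(z+z^2)$. This proves \eqref{eq.s3}.
\end{proof}

\section{Braided Rings}
\label{sec.ring}

\subsection{Variational Setting for Braided Rings}

Let $(r,\theta,x_3)$ be cylindrical coordinates, and put $y:=(r-R,-x_3)$ and $s:=R\theta$. The coordinates $(y_1,y_2,s)$ are positively oriented. The metric is $dy^2+h^2ds^2$ and the volume element is $h\,dy\,ds$. Let $\mathsf C:=\{y=0\}$ be the circle of radius $R$, and let $\mcT_t:=\{|y|<t\}$.

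A closed braid $w$ on $\R/2\pi R\Z$ traces a link $\Gamma[w]$ near $\mathsf C$. By Alexander's theorem \cite{Alexander}, there is a free homotopy class $\mathfrak B$ of closed braids, with some number $N\ge2$ of strands, whose links are isotopic to $\Gamma$. We fix $\mathfrak B$.

For $U\in\vac+H^1(\R^3)$, the slice $U(s)$ consists of $u$ and the two $y$-components of $A$ on $\D\times\{s\}$. It is continuous in $s$ with values in $L^2(\D)$, and belongs to $H^1(\D)$ for almost every $s$. Put $T_sU:=(D_su,F_{s1},F_{s2})$. The gauge in which $A_s=0$ shows that
\begin{equation}
\label{eq.metric}
\sfd(U(s),U(s'))\le\int_s^{s'}\|T_sU\|_{L^2(\D)} .
\end{equation}

\subsubsection*{Admissible Class}

For $M>0$ and $0<\delta'\le\delta$, let $\mcN(M,\delta')$ be the set of $Z\in X$ for which there is $w^0\in\mathfrak B$ with
\[
\sep w^0(s)\ge0.9a,\qquad\diam w^0(s)\le d_0a,\qquad\max_j|w_j^0(s)|\le Ma\qquad\text{for all }s,
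\]
and
\[
\sup_s\sfd(U(s),V_{w^0(s)})<\delta',\qquad G(U;\R^3\setminus\mcT_{\ell/4})<\delta' .
\]
The constant $d_0$ is chosen below. The set $\mcN(M,\delta')$ is gauge invariant and open in $X$.

\subsubsection*{Lagrange Functional}

We use the conserved functional
\begin{equation}
\label{eq.L}
\mcL:=H-v\Pi+\frac{a^{3/2}}R\sqrt{1+(v\Pi-\pi NmR)^2}.
\end{equation}
The last term fixes the mean radius of the ring. The reference value is
\[
\mcL_0:=2\pi R\big(\tfrac12Nm-\nu\varepsilon^2\big).
\]

\subsection{The Energy Barrier}

The goal of this section is the following proposition.

\begin{proposition}
\label{prop.barrier}
There exist $d_0,\Lambda,M$, depending only on $\mathfrak B$ and $\kappa$, such that for small $\rho$ there is a number $\mcL_*$ with the following properties.
\begin{enumerate}
\item[(i)] Some $Z\in\mcN(M,\delta)$ satisfies $\mcL[Z]<\mcL_*$.
\item[(ii)] Every $Z\in\mcN(M,\delta)$ with $\mcL[Z]\le\mcL_*$ has a translate in $\mcN(M,\delta/2)$.
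\end{enumerate}
\end{proposition}

Its proof rests on an upper and a lower bound. Both use the identities
\begin{gather}
v\rho\int\eta Y\cdot\mu\,dx=\frac m{4\pi}\int\!\!\int_\D\eta h^2\mu(U(s))\,dy\,ds,\label{eq.id1}\\
m\sum_jh_j-\frac m2\sum_jh_j^2=\frac{Nm}2-\frac m{2R^2}\sum_j(\Re w_j)^2.\label{eq.id2}
\end{gather}

\begin{lemma}
\label{lem.upper}
There exists $C_{\mathfrak B}>0$, independent of $\Lambda$, such that for $d_0,M\ge C_{\mathfrak B}$ and small $\rho$ some $Z\in\mcN(M,\delta)$ satisfies
\[
\mcL[Z]<\mcL_*:=\mcL_0+C_{\mathfrak B}\Lambda\frac{a^2}R .
\]
\end{lemma}

\begin{proof}
Start from an optimal configuration with barycentre $0$. Dilate it, perform the braid at a large scale, and contract it again. This gives a smooth loop in $\mathfrak B$ with barycentre $0$ and $\sep\ge1$. Let $\hat w(\theta)$ run through this loop for $0\le\theta\le1/\Lambda$ and be at rest for the remaining $\theta$. By Proposition \ref{prop.W}, $\Phi(\hat w)\le C$ during the motion and $\Phi(\hat w)=o(1)$ at rest. Hence
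\begin{equation}
\label{eq.test}
\int_0^{2\pi}\big(|\hat w'|^2+\Lambda^2|\Phi(\hat w)|\big)\,d\theta\le C'_{\mathfrak B}\Lambda .
\end{equation}

Put $w(s):=a\hat w(s/R)$. In $\mcT_\ell$, define $U$ by $U(s)=V_{w(s)}$ and $A_s=-\sum_j\partial_sw_j\cdot A_j$. Then $T_sU=-\sum\partial_sw_{j,k}T^j_k$. In $\ell/2<|y|<\ell$, cut off the negligible functions $1-|u|$ and $A-\nabla\arg u$. On $\partial\mcT_\ell$, the map $u$ is homotopic to $(y/|y|)^N$, which is the phase of an axisymmetric ring. It therefore extends to a smooth unimodular function on $\R^3\setminus\mcT_\ell$ that equals $1$ outside a compact set. There we put $A=\nabla\arg u$, so that $g(U)=0$.

Let $\phi_*\in H^1$ solve $(-\Delta+|u|^2)\phi_*=\rho(|u|^2-1)$, and put $P:=L_U\phi_*$. Then $Z=(U,P)\in\mcN(M,\delta)$ if $C_{\mathfrak B}$ is large. The Laplacian is $\Delta_y+(Rh)^{-1}\partial_{y_1}+h^{-2}\partial_s^2$. By Lemma \ref{lem.super}, $\phi:=\eta\phi_{w(s)}$ therefore solves the equation for $\phi_*$ with an error $O(R^{-1})$ in $L^2(\D)$ on each slice. By \eqref{eq.LL}, $\|P-L_U\phi\|^2=O(R^{-1})$. Since $\|T_3U\|^2=O(R)$, it follows from \eqref{eq.s3} that $v(P,T_3U)=o(a^2/R)$.

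By Lemma \ref{lem.gauge} (ii), \eqref{eq.id1} and \eqref{eq.s2}, we have $v\rho\,\mcI[U]=\frac m2\int\sum h_j^2\,ds+O(R^{-1})$. As $\sum w_j=0$, this gives $v\Pi-\pi NmR=o(1)$. The last term of \eqref{eq.L} is thus $o(a^2/R)$. Combining \eqref{eq.dual}, the equality case of \eqref{eq.s1}, \eqref{eq.id2} and $\varepsilon^2R=\Lambda^2a^2/R$, we obtain
\[
\mcL[Z]\le\mcL_0+\frac{a^2}R\Big(\int_0^{2\pi}\big(C|\hat w'|^2+\Lambda^2\Phi(\hat w)\big)\,d\theta+o(1)\Big).
\]
The lemma follows from \eqref{eq.test}.
\end{proof}

We now fix $d_0:=N+C_{\mathfrak B}+2$.

\begin{lemma}
\label{lem.lower}
There exist $\Lambda$ and $M_0\ge C_{\mathfrak B}$ such that the following holds for each fixed $M$ and small $\rho$. Let $Z\in\mcN(M,\delta)$ with $\mcL[Z]\le\mcL_*$. Let $w(s)$ be the centre of $U(s)$, and put $\phi:=\eta\phi_{w(s)}$. Then $w\in\mathfrak B$, and:
\begin{enumerate}
\item[(i)] $\sep w\ge0.9a$ and $\diam w\le d_0a$.
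\item[(ii)] $\Gamma[w]$ lies within distance $M_0a$ of a circle $\mathsf C+x_0$ with $|x_0|\le(M+M_0)a$.
\item[(iii)] $\sup_s\sfd(U(s),V_{w(s)})+G(U;\R^3\setminus\mcT_{\ell/4})+\|P-L_U\phi\|+\|\partial_sw\|=o(1)$, and $H[Z]=O(R)$.
\item[(iv)] $G(U;B(x,1))\le Ce^{-\dist(x,\Gamma[w])}+o(1)$ for all $x$, and $G(U;B(x,1))\ge c_0$ for $x\in\Gamma[w]$.
\end{enumerate}
Moreover, $\mcL[Z]\ge\mcL_0-O(a^2/R)$.
\end{lemma}

\begin{proof}
\emph{Step 1: Slicing.} Let $\zeta(s)$ and $z(s)$ be as in Lemmas \ref{lem.centre} and \ref{lem.slice}. By \eqref{eq.lip} and \eqref{eq.metric}, $w$ is an $H^1$ loop, and
\begin{equation}
\label{eq.speed}
\sqrt\pi\,|\partial_sw|\le\big(1+C\|\zeta(s)\|+o(1)\big)\|T_sU\|_{L^2(\D)}\qquad\text{a.e.}
\end{equation}
It stays within distance $1$ of $w^0$, so $w\in\mathfrak B$. Also $\phi\in H^1(\R^3)$, with $\|\partial_s\phi\|_{L^2(\D)}\le C\rho\|T_sU\|_{L^2(\D)}$. Put $Q:=P-L_U\phi$ and
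\[
\mcK:=\int\|T_sU\|_{L^2(\D)}^2\,ds,\qquad\mcY:=\|Q\|^2+\int z^2\,ds+G(U;\R^3\setminus\mcT_\ell).
\]
By \eqref{eq.s4},
\begin{equation}
\label{eq.G}
G(U)\le C(R+\mcK+\mcY),\qquad G(U;\R^3\setminus\mcT_{\ell/4})\le C(R^{-1}+\mcK+\mcY).
\end{equation}

Apply Lemma \ref{lem.gauge} (ii) with $\Omega=\R^3\setminus\overline{\mcT_{\ell/3}}$, and then use \eqref{eq.id1} and \eqref{eq.s2}. Since $v\rho\le C/R$, $|x||\nabla\eta|\le CR/\ell$ and $R^{-1}\int z\,ds\le C(a/R+\mcY/a)$, we obtain
\begin{equation}
\label{eq.I}
\Big|v\rho\,\mcI[U]-\frac m2\int\sum_jh_j^2\,ds\Big|\le C\Big(\frac aR+\frac{\mcK+\mcY}a\Big).
\end{equation}
Next, $v|(Q,T_3U)|\le\frac14\|Q\|^2+2v^2G(U)$. The product $(L_U\phi,T_3U)$ is minus the integral over $s$ of the product in \eqref{eq.s3}, up to a term bounded by $C\rho\mcK$. Hence
\begin{equation}
\label{eq.kin}
v|(P,T_3U)|\le\frac14\|Q\|^2+C\Big(\frac{a^2}R+\frac{\mcK+\mcY}a\Big).
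\end{equation}
In $\mcT_\ell$, the three-dimensional density $e(U,\phi)$ is that of the slice plus $(|T_sU|^2-|\partial_s\phi|^2)/(2h^2)$. Outside $\mcT_\ell$ it equals $g(U)$. Thus \eqref{eq.dual}, \eqref{eq.s1}, \eqref{eq.id2}, \eqref{eq.I} and \eqref{eq.kin} give
\begin{multline}
\label{eq.main}
H-v\Pi-\mcL_0\ge\big(\tfrac12-o(1)\big)\mcK+c_0\mcY-C\frac{a^2}R\\
+\frac{a^2}R\int_0^{2\pi}\Big(\Lambda^2\Phi(\hat w)-\frac m2\sum_j(\Re\hat w_j)^2\Big)d\theta,
\end{multline}
where $\hat w(\theta):=w(R\theta)/a$. The constants $c_0,C$ do not depend on $\Lambda$ or $M$.

\emph{Step 2: A priori bounds.} We have $|\hat w_j|\le M+1$, $\Phi\ge-o(1)$ and $\mcL\le\mcL_*$. Therefore \eqref{eq.main} proves the last assertion of the lemma, as well as
\[
\mcK+\mcY=O(a^2/R),\qquad v\Pi-\pi NmR=O(a^{1/2}).
\]
The function $\|\zeta(s)\|$ is the $\sfd$-distance of $U(s)$ from a fixed set. By \eqref{eq.metric} and the one-dimensional Sobolev inequality, $\sup_s\|\zeta(s)\|^2\le C(\mcK+\mcY)$. Together with \eqref{eq.speed}, \eqref{eq.G} and \eqref{eq.s4}, this proves (iii) and (iv). It also shows that $\hat w$ is bounded in $H^1$ as $\rho\to0$.

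Let $\bar w:=N^{-1}\sum\hat w_j$ and $\tilde w_j:=\hat w_j-\bar w$. By \eqref{eq.I} and \eqref{eq.kin}, $v\Pi-\pi NmR=Nma\int\Re\bar w\,d\theta+o(1)$. Hence
\begin{equation}
\label{eq.mean}
\int_0^{2\pi}\Re\bar w\,d\theta=o(1).
\end{equation}

\emph{Step 3: The reduced functional.} Insert \eqref{eq.speed} and $m=\pi+o(1)$ in \eqref{eq.main}. We find that the functional \eqref{eq.intro}, evaluated at $\hat w$, is at most $C_{\mathfrak B}\Lambda+C$.

The first harmonic of $\Re\bar w$ and the mean of $\Im\bar w$ correspond to translations. Write their contribution to $\bar w$ as $\bar w_0=(x_0\cdot\be_r-\ii x_0\cdot\be_3)/a$ with $x_0\in\R^3$. Fourier series and \eqref{eq.mean} give
\[
\int_0^{2\pi}\big(|\bar w'|^2-(\Re\bar w)^2\big)\,d\theta\ge c_0\|\bar w-\bar w_0\|_{L^\infty}^2-o(1).
\]
Since $\sum\tilde w_j=0$ and $|\tilde w_j|\le d_0+1$, we conclude that
\begin{equation}
\label{eq.reduced}
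\begin{split}
c_0\|\bar w-\bar w_0\|^2_{L^\infty}+\int_0^{2\pi}\Big(\frac\pi2|\tilde w'|^2+\Lambda^2\Phi(\hat w)_+\Big)d\theta
&\le C_{\mathfrak B}\Lambda+C(1+d_0)^2\\
&\le(C_{\mathfrak B}+1)\Lambda .
\end{split}
\end{equation}
Here we have fixed $\Lambda\ge C_{\mathfrak B}+1$ so large that the last inequality holds. This choice is independent of $M$.

The first term in \eqref{eq.reduced} bounds $|\hat w_j-\bar w_0|$ independently of $M$. The circle $\mathsf C+x_0$ is the graph of $a\bar w_0+o(1)$, and $|x_0|=a\|\bar w_0\|_{L^\infty}$. This proves (ii).

Suppose that $\sep\hat w<0.9$ somewhere. By the $H^1$ bound, $\sep\hat w\le0.95$ on an interval whose length is independent of $\rho$. For small $\rho$, this contradicts \eqref{eq.reduced} and Lemma \ref{lem.Phi}.

Finally, let $d(\theta):=\diam\hat w(\theta)$, so that $|d'|^2\le2|\tilde w'|^2$. Where $d\ge N$, Lemma \ref{lem.Phi} shows that the integrand in \eqref{eq.reduced} is at least
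\[
\tfrac\pi4|d'|^2+\tfrac12\Lambda^2\ge\Lambda|d'| .
\]
We cannot have $d\ge N$ everywhere, since $\pi\Lambda^2>(C_{\mathfrak B}+1)\Lambda$. Therefore $\max d\le N+C_{\mathfrak B}+1<d_0$. This proves (i).
\end{proof}

Lemma \ref{lem.lower} leaves only one way to exit the admissible class, namely by a rigid drift. We remove it by recentring.

\begin{proof}[Proof of Proposition \ref{prop.barrier}]
Take $M:=M_0+2$. Then (i) is Lemma \ref{lem.upper}. Let $Z$ be as in (ii), with $w$ and $x_0$ given by Lemma \ref{lem.lower}. Put $Z_t:=Z(\cdot+tx_0)$, so that $\mcL[Z_t]=\mcL[Z]$. The set of $t\in[0,1]$ with $Z_t\in\mcN(3M,\delta)$ is open and contains $0$.

For such $t$, apply Lemma \ref{lem.lower} to $Z_t$, with $3M$ in place of $M$, and let $w^t$ be the resulting braid. By part (iv) of that lemma for $Z$ and for $Z_t$, the link $\Gamma[w^t]$ lies within distance $a$ of $\Gamma[w]-tx_0$. Hence
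\[
\max_j|w_j^t|\le(M_0+1)a+(1-t)|x_0|\le3Ma .
\]
By parts (i) and (iii), $Z_t\in\mcN(3M,\delta/2)$. Since $t\mapsto Z_t$ is continuous in $X$, the set of such $t$ is also closed, and so it contains $1$. For $t=1$ the last estimate gives $Z_1\in\mcN(M,\delta/2)$.
\end{proof}

\section{Knotted Solitons}
\label{sec.solitons}

Keep the parameters of Proposition \ref{prop.barrier}. Let $\mcN$ be the union of all translates of $\mcN(M,\delta)$, which is open in $X$. Define
\[
\sfS:=\Big\{Z\in\mcN:\mcL[Z]=\inf_{\mcN}\mcL\Big\}.
\]
By Lemmas \ref{lem.upper} and \ref{lem.lower}, the infimum is finite and less than $\mcL_*$.

\subsection{Orbital Stability}

In this subsection $\rho$ is small and fixed. We deduce Theorem \ref{thm.B} from the following proposition, which also proves the first assertion of Theorem \ref{thm.A}.

\begin{proposition}
\label{prop.compact}
If $Z_n\in\mcN$ and $\mcL[Z_n]\to\inf_\mcN\mcL$, then a subsequence converges in $X$ to an element of $\sfS$, after translations and gauge transformations.
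\end{proposition}

\begin{proof}
In this proof, $o(1)$ refers to $n\to\infty$. By Proposition \ref{prop.barrier} and Lemma \ref{lem.lower}, we may assume that $Z_n\in\mcN(M,\delta/2)$ and that $H[Z_n]$ is bounded. Use the Coulomb gauge in $B_{4R}$, and the gauge of Lemma \ref{lem.gauge} in the simply connected set $\{|x|>2R\}$. On the overlap, the two gauge functions differ by a function bounded in $H^2$ modulo $2\pi\Z$. Interpolating with a cutoff, we make $U_n-\vac$ bounded in $H^1$. Pass to a weak limit $Z=(U,P)$.

The Gauss law passes to the limit by local compactness. The slices $U_n(s)$ converge in $L^2(\D)$ uniformly in $s$, and $G(\cdot\,;\R^3\setminus\mcT_{\ell/4})$ is weakly lower semicontinuous. Hence $Z\in\mcN(M,\delta)$.

Put $U_n':=\vac+U_n-U$ and $Z_n':=(U_n',P_n-P)$. The integrands of $H$ and $\Pi$ are polynomials. All mixed terms tend to zero, because $U_n-U\rightharpoonup0$ in $H^1$, $U_n-U\to0$ in $L^4_{\rm loc}$, and $P_n-P\rightharpoonup0$ in $L^2$. Thus
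\begin{equation}
\label{eq.split}
H[Z_n]=H[Z]+H[Z_n']+o(1),\qquad\Pi[Z_n]=\Pi[Z]+\Pi[Z_n']+o(1).
\end{equation}
Let $0\le\eta_\infty\le1$ be smooth, equal to $0$ on $B_{2R}$ and to $1$ outside $B_{3R}$. Put $U_n'':=\vac+\eta_\infty(U_n-U)$. For the same reasons, $\mcI[U_n'']=\mcI[U_n']+o(1)$ and
\[
G(U_n'')=\int\eta_\infty^2g(U_n')+o(1)=\int\eta_\infty^2\big(g(U_n)-g(U)\big)+o(1)\le\frac\delta2+o(1).
\]
Lemma \ref{lem.gauge} (ii), applied to $U_n''$, gives $|\mcI[U_n']|\le CG(U_n')+o(1)$. Consequently $|\Pi[Z_n']|\le CH[Z_n']+o(1)$.

Now $\mcL-H$ is a $2v$-Lipschitz function of $\Pi$, and $v$ is small. By \eqref{eq.split},
\[
\mcL[Z_n]\ge\mcL[Z]+\tfrac12H[Z_n']+o(1).
\]
It follows that $Z\in\sfS$ and $H[Z_n']\to0$. In particular $P_n\to P$.

By Lemma \ref{lem.gauge} (i) with $\Omega=\R^3$, there are $\chi_n\in H^2$ with $(U_n')^{\chi_n}-\vac\to0$ in $H^1$. Then $\nabla\chi_n\rightharpoonup0$ in $H^1$ and $e^{\ii\chi_n}\to1$ in $L^2_{\rm loc}$. Hence $(e^{\ii\chi_n}-1)(u-1)\to0$ in $H^1$ and $(e^{\ii\chi_n}-1)p\to0$ in $L^2$. So the gauge transform of $Z_n$ by $\chi_n$ converges to $Z$.
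\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.B}]
The set $\mcN_*:=\mcN\cap\{\mcL\le\mcL_*\}$ is relatively open in $\{\mcL\le\mcL_*\}$. It is also closed. Indeed, let $Z_n\in\mcN_*$ converge to $Z$. By Proposition \ref{prop.barrier}, a translate of $Z_n$ lies in $\mcN(M,\delta/2)$. For large $n$, the same translate of $Z$ then lies in $\mcN(M,\delta)$. Since $\mcL$ is conserved, a solution that starts in $\mcN_*$ stays there.

Suppose that the theorem fails. Then there are solutions $Z_n$ and times $t_n$ with $\dist(Z_n(0),\sfS)\to0$ and $\dist(Z_n(t_n),\sfS)\ge\varepsilon_1$. The set $\sfS$ is compact modulo translations and gauge transformations, and these preserve $\dist$, $\mcN$ and $\mcL$. Hence $Z_n(0)\in\mcN_*$ for large $n$, and $\mcL[Z_n(0)]\to\inf_\mcN\mcL$. So $Z_n(t_n)$ is a minimizing sequence in $\mcN$, which contradicts Proposition \ref{prop.compact}.
\end{proof}

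\subsection{Travelling Waves and Their Zero Sets}

\begin{proof}[Proof of Theorem \ref{thm.A}]
It remains to prove the second and third assertions. Let $Z\in\sfS$, translated so that $Z\in\mcN(M,\delta)$. Let $w$ and $\phi$ be as in Lemma \ref{lem.lower}.

\emph{Step 1: The Euler--Lagrange equations.} The Gauss law is a smooth constraint with values in $H^{-1}$. Its derivative is onto, because $L_U^*L_U=-\Delta+|u|^2$ is an injective compact perturbation of $-\Delta+1:H^1\to H^{-1}$. By \eqref{eq.L}, $d\mcL=dH-c\,d\Pi$ at $Z$, with $c=v(1+o(1))\in(0,1)$. Hence there is a multiplier $\varphi\in H^1$ such that $Z$ is a free critical point of
\[
H-c\Pi-(P,L_U\varphi)+\rho\int\varphi(|u|^2-1).
\]
Variation of $P$ gives
\begin{equation}
\label{eq.P}
P=-cT_3U+L_U\varphi .
\end{equation}
Put $D_t:=-cD_3+\ii\varphi$, so that $p=D_tu$. The derivative of $\mcI$ is $(-2\ii D_3u,(1-|u|^2)\be_3)$. Varying $u$ and $A$, and using the Gauss law in the second case, we find
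\begin{equation}
\label{eq.TW}
\begin{gathered}
D_t^2u-2\ii\rho D_tu=\Delta_Au+\tfrac\lambda2(1-|u|^2)u,\qquad-c\,\partial_3E+\curl\curl A=J,\\
\ip{\ii u}{D_tu}-\dv E=\rho(|u|^2-1).
\end{gathered}
\end{equation}
These equations say that $U(\cdot-ct\be_3)$ solves \eqref{AH} after the gauge transformation
\[
\chi(x,t)=\int_0^t(\varphi+cA_3)(x-ct'\be_3)\,dt'.
\]

\emph{Step 2: Uniform regularity.} By Lemma \ref{lem.lower} (iv), $U$ is bounded in $H^1$ in the Coulomb gauge of any ball of fixed radius. The bound is uniform in the position of the ball and in $\rho$. By \eqref{eq.P} and Lemma \ref{lem.lower} (iii), $L_U\varphi$ is bounded in $L^2$ on such balls. The same part of the lemma bounds $\|u\|$ from below on them. Hence $\varphi$ is bounded in $H^1$ there.

Insert \eqref{eq.P} in \eqref{eq.TW}. In the Coulomb gauge, we obtain a second-order system for $(u,A,\varphi)$. Its principal part has constant coefficients and equals $-\Delta+O(c)\nabla^2$, so it is strongly elliptic. The remaining terms are polynomials of degree at most three in the unknowns, or first derivatives multiplied by affine functions of the unknowns. They are bounded in $L^{3/2}$. Interior estimates give bounds in $W^{2,3/2}$, then in $W^{2,p}$ for all $p<3$, and then in every $C^k$. All these bounds are uniform in $\rho$.

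On balls far from the ring, the bounds are linear in the local $H^1$-norm of $(U-\vac,\varphi)$. Patching the local gauges as in Lemma \ref{lem.gauge} and Proposition \ref{prop.compact} therefore gives a representative with $(U-\vac,\varphi)\in H^k(\R^3)$ for all $k$. This proves the second assertion.

\emph{Step 3: The zero set.} Consider any sequence $\rho\to0$, with elements $Z$ as above and points $x\in\R^3$. By Step 2, a subsequence of $u(x+\cdot)$ converges in $C^1$, in the Coulomb gauge of any fixed ball.

If $\dist(x,\Gamma[w])\to\infty$, the limit has modulus $1$ by Lemma \ref{lem.lower} (iv). Otherwise we may take $x\in\Gamma[w]$. By Lemma \ref{lem.lower} (iii), $w$ is asymptotically constant on bounded $s$-intervals, and $|u|-|u_w|\to0$ in $L^2$ on each slice. So the limit has modulus $f_0(|y|)$, in the coordinates $(y,s)$ centred at $x$. It vanishes only on the line $y=0$. Since $f_0'(0)>0$, its derivative in $y$ is invertible there.

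Consequently, for small $\rho$, the function $u$ has exactly one zero in each slice within distance $o(1)$ of each $w_j(s)$, and it has no other zeros in $\R^3$. At these zeros $\nabla_yu$ is invertible. By the implicit function theorem, $\{u=0\}$ is a smooth closed braid uniformly close to $w$. As $\sep w\ge0.9a$, it belongs to $\mathfrak B$. It is therefore isotopic to $\Gamma$.
\end{proof}

\begin{remark}
The proof also gives the size of the solitons. They are braids of thickness comparable to $a=(t_*+o(1))/\rho$ around a circle of radius $R\asymp a^{7/4}e^{a/2}$. Their speed is $c=(1+o(1))/(2\rho R)$, which is the value predicted by the LIE for that circle.
\end{remark}

\end{document}
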